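\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\title[Regular algebras of dimension four]{Regular algebras of dimension four\\ and the noetherian property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Hm}{H_{\mathfrak m}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GK}{GKdim}

\begin{document}

\begin{abstract}
We prove that an Artin--Schelter regular algebra of global dimension four is noetherian as soon as it is a domain. Nothing is assumed on the generators, the relations or the ground field, and no classification is used. The same argument shows that a regular noncommutative four-plane containing a quadric, for instance the one that defines a three-sphere, is always a noetherian domain.
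\end{abstract}

\maketitle
\tableofcontents
\parskip 1ex

\section{Introduction}

Noncommutative four-planes and three-spheres usually come to us through generators and relations. This is so for Sklyanin's algebras \cite{Skl}, for the planes of Connes and Dubois-Violette \cite{CDV}, and for the family $\mathbf A_{\ell,p}$ of Landi and Pagani \cite{LP}, which contains both. Among such presentations, the true analogues of a polynomial ring are singled out by the regularity condition of Artin and Schelter \cite{AS}, which also lies behind the pre-regular forms and volume forms of \cite{DV,LP}. Two basic conjectures, going back to \cite{AS}, say that every regular algebra is noetherian and that every regular algebra is a domain (see the survey \cite{Ro}).

In dimension three both were proved by classifying the algebras \cite{ATV1,ATV2,Ste}. In dimension four no classification is available, and the noetherian property has been obtained one family at a time: for Sklyanin algebras in \cite{SS}, for central extensions in \cite{LSV}, for some $\mathbb Z^2$-graded algebras in \cite{LPWZ}, and for further families in the recent work \cite{Nak}. The closest general result that we know is due to Artin, Tate and Van den Bergh, who showed that a noetherian regular algebra of dimension four is a domain \cite[Thm.~3.9]{ATV2}.

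In this paper we prove the converse: \emph{every regular domain of dimension four is left and right noetherian} (Theorem~\ref{thm:main}). The two conjectures are therefore equivalent for noncommutative four-planes. For planes with a central or normal quadric that is not a zero divisor, we prove both of them (Corollary~\ref{cor:spheres}). This covers the three-spheres $\sum_\mu x_\mu^2=1$ in all regular four-planes where that quadric is central and not a zero divisor. Whether an arbitrary regular algebra of dimension four is a domain is not settled here.

The difficulty is that, without a chain condition, a finitely presented module may have infinitely many syzygies. Its growth then need not be polynomial, nor its multiplicity an integer. In \S\ref{sec:trunc} we cut an infinite resolution at a finite degree and obtain two inequalities, in which each new generator or relation costs one unit. The idea of truncating a Betti table is borrowed from Eisenbud and Schreyer \cite{ES}, although the vector bundles they use are not available to us.

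In \S\ref{sec:two} we show that a module cannot grow fast in both directions of the grading (Lemma~\ref{lem:neck}). This gives complete control of modules of codimension two, after which duality can be used in the manner of \cite{ATV2,Lev}. An induction on the multiplicity, alternating between left and right modules, deals with codimension one in \S\ref{sec:noeth}. The last section contains the applications to planes and spheres.

\section{The regular algebras $A$}\label{sec:reg}

The ground field $\kk$ is arbitrary. Algebras are connected graded and locally finite. Modules are graded and, unless we say otherwise, locally finite and bounded below. All statements are meant for both left and right modules.

We write $M^{\le d}$ for the submodule of $M$ generated by the elements of degree at most $d$. If $F$ is the minimal free resolution of $M$, then $\beta_{ij}(M)$ is the number of basis elements of degree $j$ in $F_i$. The differential sends $F_i^{\le d}$ into $F_{i-1}^{\le d-1}$, so $F^{\le d}$ is a subcomplex. We put $\E^iM=\Ext^i_A(M,A)$ and $M^*=\E^0M$.

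\subsection{Definition and first properties}

\begin{defi}
An algebra $A$ is \emph{regular of dimension four} if it has global dimension four and finite Gelfand--Kirillov dimension, and if $\E^i\kk$ is zero for $i\ne4$ and one-dimensional for $i=4$.
\end{defi}

Let $A$ be such an algebra. The definition is left-right symmetric, and the minimal resolutions of $\kk$ on the two sides are finitely generated and dual to each other \cite[Prop.~3.1]{SZ}. Hence $A$ is finitely presented, and its Hilbert series is $h_A(t)=1/p(t)$ for a palindromic polynomial $p$. The order of the zero of $p$ at $t=1$ is $\GK A$, which is therefore even and positive.

A module is \emph{perfect} if all terms of its minimal resolution are finitely generated. Finite-dimensional modules are perfect. If two modules in a short exact sequence are perfect, so is the third. Thus, if all homology modules but one of a finite complex of perfect modules are perfect, so is the remaining one. The following standard facts need no chain condition.
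\begin{enumerate}[(R1)]
\item $\operatorname{Tor}_4(M,\kk)$ is a shift of the socle of $M$. So $\pd M\le3$ if and only if $M$ has no socle.
\item The functors $\Hm^i=\varinjlim\Ext^i_A(A/A_{\ge n},-)$ commute with direct sums, and $\Hm^i(M)=0$ for $i<4-\pd M$. The module $\Hm^0(M)$ is the sum of the finite-dimensional submodules of $M$. It is finite-dimensional if $M$ is perfect, by (R1).
\item The functor $\E^4$ is an exact duality on finite-dimensional modules, so $\Hm^4(A)$ is a shift of the graded vector space dual of $A$. Hence, for $F$ finitely generated and free, $\Hm^4(F)$ is the graded dual of $F^*$, naturally in $F$ and up to a fixed shift.
\end{enumerate}

A domain $A$ of finite Gelfand--Kirillov dimension is an Ore domain. It has a graded division ring of fractions $K$, the same on both sides, and modules have a \emph{rank}.

\begin{lem}\label{lem:gk}
If $A$ is a domain, then $\GK A\ge4$.
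\end{lem}

\begin{proof}
Otherwise $\GK A=2$. By \cite[Thm.~0.1]{ASt}, $K=K_0[z^{\pm1};\sigma]$, where $K_0$ is a division ring, finite over its centre $Z$, and $Z$ is a finitely generated field of transcendence degree one. The ring $K_0\otimes K_0^{\rm op}$ is Azumaya over the one-dimensional Gorenstein ring $Z\otimes Z$. So $K^e=K\otimes K^{\rm op}$, obtained from it by two skew Laurent extensions, has injective dimension at most three. But $A$ is a perfect bimodule, and $\Ext^4_{A^e}(A,A^e)$ is $A$ twisted by an automorphism \cite[Lem.~1.2]{RRZ}. Localizing gives $\Ext^4_{K^e}(K,K^e)\ne0$, a contradiction.
\end{proof}

\subsection{Torsion modules}\label{sec:tors}
Until the end of \S\ref{sec:noeth}, the algebra $A$ is regular of dimension four and satisfies one of two hypotheses.
\begin{itemize}
\item[(D)] $A$ is a domain. Here \emph{torsion} means of rank zero.
\item[(Q)] $\GK A\ge4$, and $A$ has a normal element $g$ of degree two that is not a zero divisor. Here \emph{torsion} means annihilated by $g$, and we put $B=A/gA$.
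\end{itemize}
The two cases have to be argued separately only in \S\ref{sec:trunc}.

\begin{defi}
A \emph{divisor} is a finitely generated torsion module $P$ with $\pd P\le1$. A module $Y$ is \emph{saturated} if it embeds in a divisor and $\pd Y\le2$. A module $M$ has \emph{grade at least two} if it is finitely presented, torsion, and $\E^1M=0$.
\end{defi}

Every finitely generated torsion module is a quotient of a divisor, namely of a sum of shifted modules $A/aA$. Torsion modules have $M^*=0$, so $\E^1$ is left exact on them. It is a duality between right and left divisors. If $M$ is perfect and torsion, all $\E^iM$ are torsion.

If $M$ is finitely presented and torsion, then $\E^1M$ is the kernel of a map of divisors, and so it is saturated by (R1). If $L\subset Y$ with $Y$ saturated, define $\bar L\subset Y$ by
\[
\bar L/L=\Hm^0(Y/L)\cong\Hm^1(L).
\]
Then $\bar L$ is saturated, again by (R1). Note that saturated modules are not yet known to be finitely generated.

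\subsection{Multiplicities}
Put $\ep=1-t$, and define $q_M$ and the integers $\delta_M(d)$ by
\[
q_M(t)=p(t)h_M(t)=\sum_{i,j}(-1)^i\beta_{ij}(M)\,t^j=\ep^2\sum_d\delta_M(d)\,t^d .
\]
Explicitly, $\delta_M(d)=\sum_{i}\sum_{j\le d}(-1)^i(d+1-j)\beta_{ij}(M)$. For subquotients of finitely generated modules, $q_M$ converges and is nonnegative on $(0,1)$. All estimates below are for $t\to1^-$. For a finite free complex $C$ we define $q_C$ by the same alternating sum.

A perfect torsion module has $q_M=e(M)\ep+O(\ep^2)$, where $e(M)$ is a nonnegative integer, its \emph{multiplicity}. Dualizing the resolution gives
\begin{equation}\label{eq:dual}
q_M(1/t)=\sum_i(-1)^iq_{\E^iM}(t).
\end{equation}
In particular $e(\E^1P)=e(P)$ for a divisor $P$.

For other modules, fix a sequence $t_n\to1^-$ and a free ultrafilter on $\mathbb N$, and let $\mu(M)$ be the limit of $q_M(t_n)/(1-t_n)$ along it. On subquotients of finitely generated torsion modules, $\mu$ is finite, nonnegative, additive and invariant under shifts. It extends $e$. Since $p=O(\ep^4)$, it vanishes when $\dim M_j$ grows at most linearly.

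In case (D), a module $M$ of rank $r$ satisfies
\begin{align}
q_M&\ge rt^j&&\text{if $M$ is generated in degrees $\le j$},\label{eq:low}\\
q_M&\le rt^j&&\text{if $M$ embeds in a free module with basis in degrees $\ge j$}.\label{eq:up}
\end{align}
Indeed, in the first case $r$ of the generators span a free submodule. In the second, $M$ projects injectively to $r$ of the coordinates.

\section{Truncated resolutions}\label{sec:trunc}

\subsection{The quadric case}
In case (Q), torsion modules of projective dimension one are matrix factorizations \cite{Ei}, possibly of infinite rank. They can be truncated exactly.

\begin{lem}\label{lem:mf}
Assume {\rm(Q)}, and let $X$ be torsion with $\pd X\le1$. Then $X^{\le d}$ is a divisor, $\pd X/X^{\le d}\le1$, and
\[
\delta_X(d)\le e(X^{\le d}),\qquad q_X\ge\ep\sum_d\beta_{0d}(X)\,t^d .
\]
If $G$ is a free $B$-module, then $\delta_G(d)=e(G^{\le d-1})+\beta_{0d}(G)$.
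\end{lem}

\begin{proof}
Write $X=F_0/F_1$ minimally, so that $F_0g\subset F_1$. The module $R_d=F_1^{\le d+1}+F_0^{\le d}g$ is a free direct summand of $F_1$, and it lies in $F_0^{\le d}$. The kernel of $F_0^{\le d}/R_d\to X$ is killed by $g$ and embeds in the free module $F_1/R_d$, so it is zero. This proves the first two assertions.

The divisor $X^{\le d}/X^{\le d-1}$ has $n_d=\beta_{0d}(X)$ generators of degree $d$. It has as many relations, of degrees $d+1$ and $d+2$. If $n_d'$ of them have degree $d+2$, its series $q$ is $\ep t^d(n_d+n_d't)$. Summing over $d$ gives the lower bound on $q_X$, and also $\delta_X(d)=e(X^{\le d})-n_d'$. For a free $B$-module $n_d'=n_d$, which gives the last formula.
\end{proof}

\subsection{Modules of projective dimension two}

\begin{lem}\label{lem:pd2}
A finitely generated torsion module $Y$ with $\pd Y\le2$ is perfect.
\end{lem}

\begin{proof}
In case (Q), write $Y=G/X$ with $G$ a finitely generated free $B$-module. Then $\pd X\le1$ and $q_X=O(\ep)$, so $X$ is a divisor by Lemma~\ref{lem:mf}.

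In case (D), let $F$ be the minimal resolution. For large $d$, the complex $F_2^{\le d}\to F_1^{\le d-1}\to F_0$ has $H_2=0$ and torsion $H_0$. So the alternating sum of its ranks is at most zero. Hence the coefficient of $t^d$ in $q_Y/\ep$ is at most $-\beta_{1d}(Y)$. As $q_Y\ge0$, the module $F_1$ is finitely generated, and then so is $F_2$.
\end{proof}

The first inequality bounds $\delta$ from below.

\begin{prop}\label{prop:lower}
Let $Y$ be saturated. For each $d$ there are an integer $m\le\delta_Y(d)-\beta_{0d}(Y)$, a finitely presented torsion module $Z$ and a saturated module $Y'$, such that
\begin{enumerate}[\rm(a)]
\item $q_Z$ and $q_{Y'}$ are both at most $m\ep+O(\ep^2)$;
\item $Z$ is perfect if all finitely generated submodules of $Y'$ are perfect;
\item any given finitely generated $L\subset Y$ is a quotient of a finitely generated submodule of $Z$, once $d$ is large.
\end{enumerate}
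In particular $m\ge0$, and therefore
\begin{equation}\label{eq:convex}
q_Y\ge\ep^2\sum_d\beta_{0d}(Y)\,t^d .
\end{equation}
\end{prop}

\begin{proof}
In case (Q), write $Y=G/X$ with $G$ a minimal free $B$-cover. Take $Z=G^{\le d-1}/X^{\le d}$, $m=e(Z)$ and $Y'=0$. By Lemma~\ref{lem:mf}, $Z$ is perfect and $\delta_Y(d)=\delta_G(d)-\delta_X(d)\ge m+\beta_{0d}(Y)$. It maps onto $Y^{\le d-1}$, which gives (c).

Assume (D). Let $F$ be the minimal resolution of $Y$, and put $C=F^{\le d}$. Then $H_2(C)=0$. Write $H_0,H_1$ for the other homology modules and $r_0,r_1$ for their ranks.

The basis elements of $F_0$ of degree $d$ span a free summand of $H_0$. Complete them to a set of $r_0$ basis elements of $C_0$ that are independent in $H_0$. Let $U\subset H_0$ be the free module they span, and put $Z=H_0/U$.

Since $F$ is exact in positive degrees, $H_1\cong H_2(F/C)$. This module has finite rank, so it is the kernel of $G_2\to G_1$, where $G=F^{\le d'}/C$ for some $d'>d$. Split the basis of $G_2$ to get $G_2=V\oplus V'$, with $V$ of rank $r_1$ and $H_1\cap V'=0$. The torsion module
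\[
L'=V/H_1\cong G_2/(H_1\oplus V')
\]
embeds in $G_1/V'$. Dividing $G_1/V'$ by a free submodule of maximal rank, we embed $L'$ in a divisor. Let $Y'=\overline{L'}$.

The function $q_Z+q_{L'}=q_C-q_U+q_V$ is a Laurent polynomial vanishing at $t=1$. Write it as $m\ep+O(\ep^2)$. Multiply by $t^{-d-1}$ and use $t^{j-d-1}=1+(d+1-j)\ep+O(\ep^2)$. This gives
\[
m=\delta_Y(d)-\sum_{U}(d+1-j)+\sum_{V}(d+1-j),
\]
where $j$ runs over the degrees of the basis elements. We have $j\le d$ in $U$ and $j>d$ in $V$, so $m\le\delta_Y(d)-\beta_{0d}(Y)$.

Now use the exact sequence $0\to H_1\to C_1/C_2\to C_0\to H_0\to0$, in which $\pd C_1/C_2\le1$. By (R2),
\[
Y'/L'\cong\Hm^1(L')\cong\Hm^2(H_1)\cong\Hm^0(H_0).
\]
The last module meets $U$ trivially, so it embeds in $Z$. Thus $q_{Y'}\le q_{L'}+q_Z$, which proves (a). If $L'$ is perfect, so are $H_1$, $H_0$ and $Z$ in turn, which proves (b). For large $d$, the generators of $L$ lift to torsion elements of $H_0$. These generate a submodule that embeds in $Z$ and maps onto $L$, which proves (c).
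\end{proof}

\subsection{Modules without socle}
The second inequality bounds $\delta$ from above. Its hypothesis $(*)$ will turn out to hold always.

\begin{prop}\label{prop:upper}
Let $M$ have grade at least two, and let $N$ be a quotient of $M$ without socle. Assume:
\begin{itemize}
\item[$(*)$] $\mu(D)=0$ for each module $D$ of grade at least two whose graded dual is, as a graded vector space and up to a shift, a submodule of $\Hm^1(N)$.
\end{itemize}
Then $N$ is perfect and $e(N)=0$.
\end{prop}

\begin{proof}
We show that $\delta_N(d)\le-b_d$ for large $d$, where $b_d$ is the number of minimal relations of $N$ of degree $d$, over $A$ in case (D) and over $B$ in case (Q). This suffices. Indeed $q_N\ge0$, so almost all $b_d$ vanish and $q_N=O(\ep^2)$. Then $N$ is the quotient of a divisor by a finitely generated module of projective dimension at most two, and Lemma~\ref{lem:pd2} applies.

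As $M$ is finitely presented, the module defined by the generators of $N$ and its relations of degree at most $d_0$ is a quotient of $M$ for large $d_0$. Fix such a $d_0$. This module is then torsion and is killed by $\E^0$ and $\E^1$.

\smallskip\noindent\emph{Case} (Q). Let $0\to X\to G_1\to G_0\to N\to0$ begin the minimal $B$-free resolution, so that $\pd X\le1$. For $d>d_0$ we get a complex of divisors
\[
\E^1G_0\longrightarrow\E^1G_1^{\le d-1}\longrightarrow\E^1X^{\le d}
\]
whose first map is injective. Let $D$ be the cokernel of the second map. Since $X^{\le d}\to G_1$ is injective, $\E^1D=0$. By (R3), the graded dual of $D$ is the kernel of $\Hm^3(X^{\le d})\to\Hm^3(G_1^{\le d-1})$. This is a submodule of $\ker(\Hm^3(X)\to\Hm^3(G_1))=\Hm^1(N)$. So $\mu(D)=0$, and Lemma~\ref{lem:mf} gives, for large $d$,
\[
\delta_N(d)+b_d\le e(G_0)-e(G_1^{\le d-1})+e(X^{\le d})\le\mu(D)=0 .
\]

\noindent\emph{Case} (D). The minimal resolution $F$ of $N$ has length at most three. Let $D_d$ be the cokernel of $(F_2^{\le d})^*\to(F_3^{\le d})^*$. It is torsion, because $F_3\to F_2$ is injective. The torsion module $\E^1D_d$ embeds in $F_2/F_3^{\le d}$. The latter is an extension of $F_2/F_3\subset F_1$ by a free module, so it is torsion-free, and $\E^1D_d=0$. By (R3), the graded dual of $D_d$ is a submodule of $\ker(\Hm^4(F_3)\to\Hm^4(F_2))=\Hm^1(N)$. Hence $\mu(D_d)=0$ for all $d$.

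Take $d>d_0$ so large that the image of $F_2^{\le d}$ contains a submodule of full rank of $\ker(F_1^{\le d_0}\to F_0)$. Put $C=F^{\le d}$ and $H^i=H^i(C^*)$, and let $r_i$ be the rank of $H^i$. We have $H^0=0$ and $H^3=D_d$.

A cocycle in $C_1^*$ vanishes on $\ker(F_1^{\le d_0}\to F_0)$. By the choice of $d_0$, it therefore agrees on $F_1^{\le d_0}$ with a unique coboundary. So $H^1$ is the module of cocycles vanishing on $F_1^{\le d_0}$. It lies in $C_1^*$ and contains the duals of the $b_d$ basis elements of degree $d$. By \eqref{eq:up},
\[
q_{H^1}\le r_1t^{-d},\qquad r_1\ge b_d .
\]

Next choose $C'=F^{\le d'}$, with $d'>d$, such that $H_2(C)\to H_2(C')$ vanishes over $K$. In the exact sequence
\[
H^2(C'^*)\longrightarrow H^2\longrightarrow H^3\big((C'/C)^*\big)\longrightarrow D_{d'}
\]
the first map has torsion image, and the last term is torsion. So the third term has rank $r_2$. It is generated in degrees at most $-d-1$, and \eqref{eq:low} gives $q_{H^2}\ge r_2t^{-d-1}-q_{D_{d'}}$. Therefore
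\[
t^{d+1}q_C(1/t)=t^{d+1}(-q_{H^1}+q_{H^2}-q_{D_d})\ge r_2-r_1t-t^{d+1}(q_{D_d}+q_{D_{d'}}).
\]
The left side equals $r_2-r_1-\delta_N(d)\ep+O(\ep^2)$. Subtract $r_2-r_1$, divide by $\ep$ and pass to the limit. We obtain $-\delta_N(d)\ge r_1\ge b_d$.
\end{proof}

\section{Modules of codimension two}\label{sec:two}

\subsection{Growth in negative degrees}
Let $M$ be a finitely presented torsion module. Let $I\subset M$ be the submodule spanned by the homogeneous $u$ with $\mu(uA)=0$. Finitely generated submodules of $I$ have $\mu=0$, although a priori $I$ itself need not. Since $A_{\ge1}$ is finitely generated, $N=M/I$ has no socle.

\begin{lem}\label{lem:neck}
Let $T\subset\Hm^1(N)$ be a locally finite submodule that vanishes in large degrees. Then $\dim T_{-k}=O(k)$ as $k\to\infty$.
\end{lem}

\begin{proof}
There is an exact sequence $0\to N\to\varinjlim\Hom_A(A_{\ge k},N)\to\Hm^1(N)\to0$, whose middle term has no socle. Let $\tilde N$ be the preimage of $T$. It is locally finite, though not necessarily bounded below, and $\tilde N_{\ge n}=N_{\ge n}$ for some $n$.

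Let $w$ bound the degrees of the generators and relations of $A$. Put $M'=M/I^{\le n+w}$. The modules $\tilde N$ and $M'$ agree in degrees $n,\dots,n+w-1$. They therefore glue to an $A$-module $S$ with
\[
S_j=\tilde N_j\quad(j<n+w),\qquad S_j=M'_j\quad(j\ge n).
\]
Let $X=S_n\oplus\dots\oplus S_{n+w-1}$ and $c=\dim X$.

For each nonzero homogeneous $u\in X$, the submodule $uA\subset M'$ has $\mu(uA)>0$, because $\mu(I^{\le n+w})=0$. We claim that these numbers are bounded below by some $\gamma>0$. Otherwise take $u_1,u_2,\dots$, all of one degree, with $\mu(u_iA)\to0$. The spans of the tails of this sequence stabilize to a subspace $U\ne0$. It is spanned by at most $c$ of the $u_i$ with $i$ as large as we please. So $\mu(UA)=0$, which is impossible.

Fix a homogeneous $a\in A$ of positive degree that is not a zero divisor. For $k\ge0$ put
\[
W=\{\xi\in S_{n-k}:\xi a=0\},\qquad V=A_k\oplus\dots\oplus A_{k+w-1}.
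\]
Since $VA=A_{\ge k}$ and $\tilde N$ has no socle, multiplication embeds $W$ in $\Hom_\kk(V,X)$. Choose a sequence, as long as possible, of elements $\xi_1,\dots,\xi_r\in W$ and homogeneous $b_1,\dots,b_r\in V$ with
\[
\xi_ib_j=0\quad(i<j),\qquad\xi_jb_j\ne0 .
\]
The common kernel of the $\xi_i$ has codimension at most $rc$ in $V$. By maximality, all of $W$ vanishes on it. So $\dim W\le rc^2$.

On the other hand, the right ideals $J_j=\{b\in A:\xi_1b=\dots=\xi_jb=0\}$ form a chain
\[
A=J_0\supset J_1\supset\dots\supset J_r\supset aA .
\]
Up to a shift, $J_{j-1}/J_j\cong\xi_jJ_{j-1}\supset(\xi_jb_j)A$. Hence $r\gamma\le\mu(A/aA)=\deg a$. Thus $\dim W$ is bounded independently of $k$. So $\dim S_j-\dim S_{j+\deg a}$ is bounded above for $j\le n$, and the lemma follows.
\end{proof}

Call a module \emph{thin} if all its quotients are perfect and have $q=O(\ep^2)$. Thin modules are perfect and noetherian. They are closed under subquotients and extensions.

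\begin{prop}\label{prop:thin}
Every module of grade at least two is thin.
\end{prop}

\begin{proof}
Let $M$ be such a module, and let $N=M/I$ be as above. By Lemma~\ref{lem:neck}, $N$ satisfies $(*)$. So $N$ is perfect and $e(N)=0$, by Proposition~\ref{prop:upper}. Then $I$ is finitely generated, so $\mu(I)=0$ and $\mu(M)=0$.

This holds for all left and right modules of grade at least two. Hence $(*)$ is always satisfied. If now $M'$ is any quotient of $M$, then $M'/\Hm^0(M')$ is perfect of multiplicity zero. So $\Hm^0(M')$ is finitely generated, hence finite-dimensional. Thus $M'$ is perfect of multiplicity zero.
\end{proof}

\subsection{Duality}

\begin{prop}\label{prop:duality}
Let $Z$ be a perfect torsion module.
\begin{enumerate}[\rm(a)]
\item $\E^iZ$ is thin for $i\ge2$, and $q_{\E^3Z}=O(\ep^3)$.
\item $\E^1Z$ is perfect and saturated, and $e(\E^1Z)=e(Z)$.
\item There is a map $Z\to\E^1\E^1Z$ with thin kernel.
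\end{enumerate}
\end{prop}

\begin{proof}
Dividing by the finite-dimensional module $\Hm^0(Z)$ changes only $\E^4Z$, which is finite-dimensional. So we may assume that $\pd Z\le3$. Dualizing the resolution twice gives a spectral sequence with terms $\E^i\E^jZ$ that converges to $Z$, placed in total degree $i-j=0$. The differential $d_r$ goes from $(i,j)$ to $(i+r,j+r-1)$. The terms vanish unless $i\ge1$ and $1\le j\le3$. Writing $X=\E^3Z$, we get
\[
\E^1X=\E^2X=0,\qquad\E^1\E^2Z\hookrightarrow\E^3X .
\]

The module $X$ is finitely presented, so it is thin by Proposition~\ref{prop:thin}. Write $q_X=f\ep^2+O(\ep^3)$, with $f\ge0$. Since $\E^4X$ is finite-dimensional, \eqref{eq:dual} gives $q_{\E^3X}=-f\ep^2+O(\ep^3)$. So $f=0$, and both $q_X$ and $q_{\E^3X}$ are $O(\ep^3)$.

As $X$ is perfect, so is the kernel of the last map in the dual resolution of $Z$. Hence $\E^2Z$ is finitely presented, and $\E^1\E^2Z$ is saturated. This module embeds in $\E^3X$, so its series $q$ is $O(\ep^3)$, and it vanishes by \eqref{eq:convex}. Thus $\E^2Z$ is thin, which proves (a).

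The only remaining cohomology module of the dual resolution is $\E^1Z$, so it is perfect, and \eqref{eq:dual} gives (b). The kernel of the edge map $Z\to\E^1\E^1Z$ is filtered by subquotients of $\E^2\E^2Z$ and $\E^3\E^3Z$. This gives (c).
\end{proof}

\begin{cor}\label{cor:complex}
Let $C$ be a finite complex of finitely generated free modules. If its homology modules are perfect and torsion, then the cohomology modules of $C^*$ are perfect.
\end{cor}

\begin{proof}
In the spectral sequence $\E^iH_j(C)\Rightarrow H^{i+j}(C^*)$, all terms are perfect, and those with $i\ge2$ are thin. Every differential has a thin target, hence a thin image. So both properties pass from each page to the next.
\end{proof}

\begin{cor}\label{cor:pure}
A nonzero perfect submodule $L$ of a divisor $P$ has $e(L)>0$.
\end{cor}

\begin{proof}
By (R2), $\bar L/L$ is finite-dimensional, so we may assume that $L$ is saturated. Suppose $e(L)=0$. Then $q_L=f\ep^2+O(\ep^3)$, and $f>0$ by \eqref{eq:convex}. Since $\E^2L\cong\E^3(P/L)$, formula \eqref{eq:dual} and Proposition~\ref{prop:duality}(a) give $q_L(1/t)=-q_{\E^1L}(t)+O(\ep^3)$. So $f\le0$, a contradiction.
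\end{proof}

\section{The noetherian property}\label{sec:noeth}

\subsection{Submodules of divisors}

\begin{prop}\label{prop:coherent}
Every finitely generated submodule of a divisor is perfect.
\end{prop}

\begin{proof}
We prove the following statement by induction on $n$, for left and right modules together.
\begin{itemize}
\item[$(\mathrm S_n)$] If $Y$ is saturated and $q_Y\le n\ep+O(\ep^2)$, then every finitely generated $L\subset Y$ is perfect.
\end{itemize}
It is vacuous for $n<0$. A divisor $P$ satisfies its hypothesis with $n=e(P)$.

Assume $(\mathrm S_{n-1})$, and let $L\subset Y$ be as in $(\mathrm S_n)$. We may replace $Y$ by $\bar L$. If $Y$ is finitely generated, it is perfect by Lemma~\ref{lem:pd2}. Then $Y/L$ is finite-dimensional, and $L$ is perfect.

Suppose that $Y$ is not finitely generated. The function $q_Y/\ep^2-n/\ep$ is bounded above, while $\sum_d\beta_{0d}(Y)=\infty$. So there are arbitrarily large $d$ with
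\[
\delta_Y(d)-\beta_{0d}(Y)\le n-1 .
\]
Apply Proposition~\ref{prop:lower} for such a $d$. By (a), the module $Y'$ satisfies the hypothesis of $(\mathrm S_{n-1})$. So $Z$ is perfect by (b), and $e(Z)\le n-1$. By (c), there are a finitely generated $Z_1\subset Z$ and a map $v\colon Z_1\to P$ with image $L$, where $P$ is a divisor containing $Y$.

By Proposition~\ref{prop:duality}, the module $\E^1\E^1Z$ is saturated and perfect, of multiplicity at most $n-1$. So the image of $Z_1$ in it is perfect by $(\mathrm S_{n-1})$. The kernel is thin. Hence $Z_1$ is perfect, and $e(Z_1)\le n-1$.

We now change sides. The module $\E^1Z_1$ is saturated and perfect, of multiplicity at most $n-1$. By $(\mathrm S_{n-1})$, the image of
\[
\E^1v\colon\E^1P\longrightarrow\E^1Z_1
\]
is perfect, and therefore so are its kernel and cokernel. Let $C$ be the cone of a lift of $v$ to the minimal resolutions. The cohomology modules of $C^*$ are the kernel and cokernel of $\E^1v$ and the $\E^iZ_1$ with $i\ge2$. All are perfect and torsion. By Corollary~\ref{cor:complex} applied to $C^*$, the module $H_0(C)=P/L$ is perfect. Hence so is $L$.
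\end{proof}

\subsection{The ascending chain condition}
We have arrived at the main result.

\begin{thm}\label{thm:main}
Let $A$ be an Artin--Schelter regular algebra of global dimension four over any field. Suppose that one of the following holds:
\begin{itemize}
\item[\rm(D)] $A$ is a domain;
\item[\rm(Q)] $\GK A\ge4$, and $A$ has a normal element of degree two that is not a zero divisor.
\end{itemize}
Then $A$ is left and right noetherian.
\end{thm}

\begin{proof}
We first show that every divisor $P$ is noetherian. Let $L_1\subset L_2\subset\cdots$ be finitely generated submodules of $P$. They are perfect by Proposition~\ref{prop:coherent}. The integers $e(L_i)$ are nondecreasing and bounded by $e(P)$, so we may assume that they are all equal.

Put $Z=P/L_1$. The image of $L_i/L_1$ in the saturated module $\E^1\E^1Z$ is perfect by Proposition~\ref{prop:coherent}, and has multiplicity zero. By Corollary~\ref{cor:pure} it vanishes. So all $L_i/L_1$ lie in the kernel of $Z\to\E^1\E^1Z$. This kernel is thin, hence noetherian, and the chain stabilizes.

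In case (D), a proper nonzero graded right ideal contains a nonzero homogeneous element $a$. It is finitely generated, because $A/aA$ is a divisor. In case (Q), the divisor $B$ is noetherian, and hence so is $A$ by \cite[Lem.~8.2]{ATV1}. The same holds on the left. Finally, for $\mathbb N$-graded rings the chain condition on graded one-sided ideals implies it for all one-sided ideals.
\end{proof}

\begin{rem}
The condition on $\E^i\kk$ cannot be omitted. There is a Koszul domain with Hilbert series $(1-t)^{-4}$, hence of global dimension four, which is not noetherian. It is a special member of the family studied by Rogalski and Sierra \cite{RS}.
\end{rem}

\section{On four-planes and three-spheres}

By \cite[Thm.~3.9]{ATV2}, a noetherian regular algebra generated in degree one, with global and Gelfand--Kirillov dimension four, is a domain. Together with Theorem~\ref{thm:main} this gives the following.

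\begin{cor}
A regular algebra generated in degree one, with global and Gelfand--Kirillov dimension four, is noetherian if and only if it is a domain.
\end{cor}

By a \emph{regular four-plane} we mean a regular algebra of dimension four with four generators $x_0,\dots,x_3$ of degree one and six quadratic relations. The self-duality of the resolution of $\kk$ forces its Hilbert series to be $(1-t)^{-4}$, so its Gelfand--Kirillov dimension is four. For planes containing a quadric we need not know in advance that the algebra is a domain.

\begin{cor}\label{cor:spheres}
Let $A$ be a regular four-plane with a normal element $g$ of degree two that is not a zero divisor. Then $A$ is a noetherian domain. In particular, if $R=\sum_\mu x_\mu^2$ is central and not a zero divisor, then the quadric $A/\langle R\rangle$ and the three-sphere $A/\langle R-1\rangle$ have noetherian coordinate algebras.
\end{cor}

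\begin{proof}
Apply case (Q) of Theorem~\ref{thm:main}, and then \cite[Thm.~3.9]{ATV2}.
\end{proof}

The quadric may be singular or non-reduced, and the relations may be arbitrary. The corollary applies to the spheres $\mathbb S^3_{\ell,p}$ of \cite{LP} whenever $\mathbf A_{\ell,p}$ is regular and $R$ is not a zero divisor. For the known examples, such as those of \cite{SS,CDV}, it derives the noetherian property from these two facts alone, with no use of elliptic curves or point modules.

For regular four-planes in general, the two conjectures recalled in the introduction now come down to one question, which we leave open: can such an algebra have zero divisors?

\end{document}
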